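\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[The Beurling--Ahlfors operator on forms]{A short proof of the $L^p$ estimate for the Beurling--Ahlfors operator on differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Petermichl--Slavin--Wick estimate $\norm{\cS}_{p\to p}\le m(p^*-1)$ for the Beurling--Ahlfors operator on forms in $\R^m$. It uses neither martingales nor a Bellman function. Minimizing one convex functional produces a Calder\'on--Zygmund decomposition in which the bad part and its transform both vanish off the bad set. This gives the bound $p^*$ in every dimension, and one more scalar inequality lowers it to $p^*-1$.
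\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Common notation}
\noindent
\begin{tabular}{ll}
$p^*$ & $\max\{p,p/(p-1)\}$, for $1<p<\infty$;\\
$E$ & a finite-dimensional complex Hilbert space, with norm $|\cdot|$;\\
$\norm{f}_p$ & the norm of $|f|$ in $L^p(\R^m)$;\\
$(f,g)$ & the real inner product $\operatorname{Re}\int_{\R^m}\langle f,g\rangle_E\,dx$;\\
$H^1,H^2$ & the Sobolev spaces $W^{1,2}(\R^m;E)$ and $W^{2,2}(\R^m;E)$;\\
$\Delta$ & $\partial_1^2+\dots+\partial_m^2$, acting on each component;\\
$\hat f$ & the unitary Fourier transform of $f$;\\
$a_+$ & $\max\{a,0\}$.
\end{tabular}

\section{Introduction}
\label{s1}

How far the derivatives of a quasiregular map can be integrated depends on the $L^p$ norm of a singular integral. In the plane this is the Beurling--Ahlfors transform $\cT$, the Fourier multiplier with symbol $\bar\xi/\xi$. T.~Iwaniec \cite{Iw} conjectured that its norm is $p^*-1$. Nazarov and Volberg \cite{NV} came within a factor $2$ of this value, and Ba\~nuelos and Janakiraman \cite{BJ} within a factor $1.575$. The conjecture was proved in 2026 by Agazzi et al.\ \cite{Ag}.

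On differential forms in $\R^m$ the corresponding operator is
$$
\cS=(d\delta-\delta d)\Delta^{-1}.
$$
Iwaniec and Martin \cite{IM} conjectured that for $m\ge2$ its norm is again $p^*-1$, which is known to be a lower bound. After work of Ba\~nuelos and Lindeman \cite{BL}, Petermichl, Slavin and Wick \cite{PSW} proved
\begin{equation}
\label{psw}
\norm{\cS}_{p\to p}\le m(p^*-1).
\end{equation}
They build a Bellman function from Burkholder's martingale inequality, derive from it a bilinear estimate for heat extensions, and then sort the matrix entries of $\cS$. Hyt\"onen \cite{Hy} replaced $m$ by $m/2+1$, using stochastic integrals and a finer matrix estimate. His proof also rests on Burkholder's theorem.

The planar proof in \cite{Ag} is variational. One real component of a periodic map is projected, in $L^2$, onto the functions whose gradient lies in the unit disk. A comparison with cones shows that almost everywhere the gradient is either unchanged or of length one. A formula in the rows of a $2\times2$ matrix then gives the quasiconvexity of an integrand of Burkholder and \v Sver\'ak, and the norm estimate follows by the arguments of Baernstein and Montgomery-Smith \cite{BM}. An extension to forms is announced in \cite{Ag}, but not proved there. A version of the projection for forms appears in \cite{SH}.

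In this paper we prove \eqref{psw} by constraining the values of a function instead of its gradient. We write
$$
\cS f=g-\Delta u,\qquad |g|\le\lambda,\qquad |g|=\lambda\ \text{ where }u\ne0.
$$
Since $\cS\Delta$ is a differential operator, $\cS\Delta u$ vanishes almost everywhere on $\{u=0\}$, and the Cauchy--Schwarz inequality does the rest. Compared with \cite{Ag}, the cone argument is replaced by one choice of test function, and the row formula by the triangle inequality. Neither step depends on the dimension or on the number of components, and we work on $\R^m$ throughout. Compared with \cite{PSW,Hy}, we need no martingale inequality, no Littlewood--Paley estimate and no formula for the entries of $\cS$.

The ingredients have the following sources. The use of an obstacle problem as a dimension-free Calder\'on--Zygmund decomposition is due to Ouyang, Spector and Stockdale \cite{OSS}. Chen, Chewi, Lu and Zhang \cite{CCLZ} adapted it to second order Gaussian Riesz transforms, including vector-valued ones. In those papers it serves to prove weak type $(1,1)$ bounds. The regularity argument in Section~\ref{s4} is of a kind going back to Brezis and Stampacchia \cite{BS}. The idea that a translation invariant variational truncation leads to the sharp constant belongs to \cite{Ag}. In the plane our Proposition~\ref{level} is a form of \cite[Theorem~1]{Ag} at the zero matrix; see also \cite[\S4.2]{DP}. The integration in $\lambda$ is that of \cite{BM}. What we add is the direct passage from the obstacle decomposition to Proposition~\ref{level}, in all dimensions at once.

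Section~\ref{s2} defines the operator and states the results. Section~\ref{s3} derives the norm estimates from the decomposition, which is then constructed in Section~\ref{s4}.

\section{The operator and the main results}
\label{s2}

\subsection{Definitions}
Let $\Lambda$ be the complexified exterior algebra of $\R^m$, with its usual Hermitian inner product. Let $d$ be the exterior derivative and $\delta$ its formal adjoint. For $\xi\in\R^m$, write $[\xi]$ for the map $\omega\mapsto\xi\wedge\omega$ on $\Lambda$. Then $\cS$ is the Fourier multiplier with symbol
$$
M(\xi)=\frac{[\xi]^*[\xi]-[\xi][\xi]^*}{|\xi|^2}.
$$
This matrix is self-adjoint. The relations $[\xi]^2=0$ and $[\xi]^*[\xi]+[\xi][\xi]^*=|\xi|^2\,\mathrm{Id}$ give $M(\xi)^2=\mathrm{Id}$. Hence $\cS$ has the following two properties.
\begin{itemize}
\item[(A)] $\cS$ is a self-adjoint isometry of $L^2(\R^m;\Lambda)$.
\item[(B)] For $u\in H^2$, the form $\cS\Delta u=(d\delta-\delta d)u$ is a combination of the derivatives $\partial_j\partial_ku$ with constant matrix coefficients.
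\end{itemize}
The norm $\norm{\cS}_{p\to p}$ on $L^p(\R^m;\Lambda)$ is the least $C$ such that $\norm{\cS f}_p\le C\norm{f}_p$ for all $f\in C_c^\infty(\R^m;\Lambda)$. Forms of mixed degree are allowed.

\subsection{Statement of the results}
Our goal is the main theorem of \cite{PSW}.

\begin{thm}
\label{main}
For every $m\ge1$ and $1<p<\infty$,
$$
\norm{\cS}_{p\to p}\le m(p^*-1).
$$
\end{thm}

A change in the last step of the proof removes the factor $m$. This gives the bound conjectured in \cite{IM} and announced in \cite{Ag}.

\begin{thm}
\label{sharp}
For every $m\ge1$ and $1<p<\infty$, we have $\norm{\cS}_{p\to p}\le p^*-1$.
\end{thm}

Both theorems come from the following decomposition, which does not involve $\cS$. Its proof is postponed to Section~\ref{s4}.

\begin{thm}
\label{dec}
Let $h\in L^2(\R^m;E)$ and $\lambda>0$. There is $u\in H^2$ such that $b:=-\Delta u$ and $g:=h-b$ satisfy
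\begin{itemize}
\item[(i)] $\norm{b}_2^2\le(h,b)$;
\item[(ii)] $|g|\le\lambda$ almost everywhere;
\item[(iii)] $|g|=\lambda$ almost everywhere on $\{u\ne0\}$.
\end{itemize}
\end{thm}

\section{Estimates for the Beurling--Ahlfors operator}
\label{s3}

Throughout this section we assume Theorem~\ref{dec}, with $E=\Lambda$.

\subsection{An inequality at a fixed height}
We recall a textbook fact about Sobolev functions.

\begin{lm}
\label{local}
If $u\in H^2$, then every $\partial_j\partial_ku$ vanishes almost everywhere on $Z:=\{u=0\}$.
\end{lm}

\begin{proof}
If $v\in H^1$ vanishes almost everywhere on $Z$, then for each $t\neq0$
$$
\one_Z(x)\,\one_Z(x+te_j)\,\frac{v(x+te_j)-v(x)}{t}=0\quad\text{for almost every }x.
$$
As $t\to0$, the last two factors converge in $L^2_{\rm loc}$ to $\one_Z$ and $\partial_jv$. Thus $\one_Z\partial_jv=0$. Apply this to $v=u$ and then to $v=\partial_ku$.
\end{proof}

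\begin{prop}
\label{level}
Let $f\in L^2(\R^m;\Lambda)$ and $s:=|f|+|\cS f|$. For every $\lambda>0$,
\begin{equation}
\label{lev}
\int_{\R^m}(s-\lambda)_+^2\,dx\le2\int_{\R^m}|f|\,(s-\lambda)_+\,dx.
\end{equation}
\end{prop}

\begin{proof}
Apply Theorem~\ref{dec} to $h=\cS f$, and put $\Omega:=\{u\ne0\}$. By Lemma~\ref{local} and (B), both $b$ and $\cS b$ vanish almost everywhere off $\Omega$. So (i) and (A) give
$$
\norm{b}_2^2\le(\cS f,b)=(\one_\Omega f,\cS b)\le\norm{\one_\Omega f}_2\,\norm{b}_2 .
$$
On $\Omega$ we have $|b|=|\cS f-g|\ge\bigl||\cS f|-\lambda\bigr|$, by (iii). Therefore
$$
\int_\Omega(|\cS f|-\lambda)^2\le\norm{b}_2^2\le\int_\Omega|f|^2 .
$$
In other words $\int_\Omega Q\le0$, where
$$
Q:=(|\cS f|-\lambda)^2-|f|^2=(s-\lambda)\bigl(|\cS f|-|f|-\lambda\bigr).
$$

We may replace $\Omega$ by $\{s>\lambda\}$. Indeed, where $s\le\lambda$ both factors are nonpositive, so $Q\ge0$. On $\{s>\lambda\}\setminus\Omega$ we have $|\cS f|=|g|\le\lambda$ by (ii), so $Q\le0$. Hence
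$$
\int_{\{s>\lambda\}}Q\le\int_\Omega Q\le0 .
$$
Since $Q=(s-\lambda)^2-2|f|(s-\lambda)$, this is \eqref{lev}.
\end{proof}

\subsection{Estimating the norm by integration over heights}

\begin{proof}[Proof of Theorem~\ref{main}]
By (A), the case $p=2$ is immediate, and the case $p<2$ follows from the case $p>2$ by duality. So let $p>2$, $f\in C_c^\infty(\R^m;\Lambda)$ and $s=|f|+|\cS f|$. Since $\hat f\in L^1\cap L^2$, we have $s\in L^2\cap L^\infty\subset L^p$.

Multiply \eqref{lev} by $\lambda^{p-3}$ and integrate over $\lambda>0$, using Tonelli's theorem and
\begin{align*}
\int_0^s(s-\lambda)^2\lambda^{p-3}\,d\lambda&=\frac{2s^p}{p(p-1)(p-2)},\\
\int_0^s(s-\lambda)\lambda^{p-3}\,d\lambda&=\frac{s^{p-1}}{(p-1)(p-2)}.
\end{align*}
The result is
\begin{equation}
\label{key}
\int_{\R^m}s^p\,dx\le p\int_{\R^m}|f|\,s^{p-1}\,dx .
\end{equation}
H\"older's inequality now gives
$$
\norm{\cS f}_p\le\norm{s}_p\le p\,\norm{f}_p .
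$$
If $m\ge2$, then $p\le m(p-1)$ and we are done. If $m=1$, then $M$ is a constant unitary matrix, so $\norm{\cS}_{p\to p}=1\le p-1$.
\end{proof}

\subsection{The sharp constant}
This subsection is not needed for Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{sharp}]
As before, let $p>2$. In place of H\"older's inequality we use an elementary inequality of Burkholder \cite{Bu}: for $0\le a\le s$,
\begin{equation}
\label{burk}
(s-a)^p-(p-1)^pa^p\le p\,(1-1/p)^{p-1}\,(s^p-pas^{p-1}).
\end{equation}
With $a=|f|$ and $s=|f|+|\cS f|$, the right side has nonpositive integral by \eqref{key}. Thus $\norm{\cS f}_p\le(p-1)\norm{f}_p$.

To check \eqref{burk}, we may take $s=p$ by homogeneity. Let $\phi(a)$ be the right side minus the left side. Then $\phi(1)=0$, and
$$
\phi'(a)/p=(p-1)^pa^{p-1}+(p-a)^{p-1}-p(p-1)^{p-1}
$$
is convex on $[0,p]$ and vanishes at $a=1$. For $\theta=(p-2)/(p-1)$, Bernoulli's inequality gives $p^\theta\le1+\theta(p-1)=p-1$, which says that $\phi'(0)\le0$. By convexity, $\phi'\le0$ on $[0,1]$ and $\phi'\ge0$ on $[1,p]$. Hence $\phi\ge0$.
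\end{proof}

\section{The variational proof of Theorem~\ref{dec}}
\label{s4}

We take for $u$ a minimizer of
$$
J(v):=\tfrac12\norm{\nabla v}_2^2+\lambda\norm{v}_1-(h,v),\qquad v\in H^1,
$$
where $J(v)=+\infty$ if $v\notin L^1$.

\subsection{Existence of a minimizer}
Let $v\in H^1\cap L^1$ and $r>0$. Splitting $\hat v$ at $|\xi|=r$, as in the proof of Nash's inequality, gives
\begin{equation}
\label{nash}
\norm{v}_2\le r^{m/2}\norm{v}_1+r^{-1}\norm{\nabla v}_2 .
\end{equation}
Fix $r$ with $r^{m/2}\norm{h}_2\le\lambda/2$. Then
$$
J(v)\ge\tfrac12\norm{\nabla v}_2^2-r^{-1}\norm{h}_2\norm{\nabla v}_2+\tfrac{\lambda}{2}\norm{v}_1 .
$$
Together with \eqref{nash}, this shows that the set $\{J\le0\}$, which contains $0$, is bounded in $H^1$. The functional $J$ is convex, and it is lower semicontinuous by Fatou's lemma. It is therefore weakly lower semicontinuous, and attains its minimum at some $u\in H^1\cap L^1$.

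\subsection{Three test functions}
Let $w\in H^1\cap L^1$ and $0<\tau<1$. By convexity,
$$
\norm{u+\tau w}_1-\norm{u}_1\le\tau\bigl(\norm{u+w}_1-\norm{u}_1\bigr).
$$
Insert this in $J(u+\tau w)-J(u)\ge0$, divide by $\tau$ and let $\tau\to0$. We obtain
\begin{equation}
\label{vi}
(h,w)-(\nabla u,\nabla w)\le\lambda\bigl(\norm{u+w}_1-\norm{u}_1\bigr).
\end{equation}
Each assertion of the theorem comes from one choice of $w$.

\smallskip
(i) Take $w=e^{t\Delta}u-u$ with $t>0$. Convolution with the heat kernel does not increase the $L^1$ norm, so the right side of \eqref{vi} is at most $0$. Put $b_t:=-w/t$. Then $\hat b_t=\mu_t\hat u$, where
$$
0\le\mu_t(\xi):=\frac{1-e^{-t|\xi|^2}}{t}\le|\xi|^2 .
$$
Plancherel's theorem and \eqref{vi} give
\begin{equation}
\label{bt}
\norm{b_t}_2^2\le(\nabla u,\nabla b_t)\le(h,b_t).
\end{equation}
In particular $\norm{b_t}_2\le\norm{h}_2$. As $t\to0$ we have $\mu_t\to|\xi|^2$, so $u\in H^2$ by Fatou's lemma. By dominated convergence, $b_t\to b=-\Delta u$ in $L^2$, and \eqref{bt} becomes (i).

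\smallskip
(ii) Since $u\in H^2$, the left side of \eqref{vi} equals $(g,w)$. By the triangle inequality, $(g,w)\le\lambda\norm{w}_1$ for every $w\in C_c^\infty(\R^m;E)$. Thus $|g|\le\lambda$ almost everywhere.

\smallskip
(iii) Take $w=-u$. Then $\lambda\norm{u}_1\le(g,u)$, so $\int(\lambda-|g|)|u|\le0$. The integrand is nonnegative by (ii), and hence vanishes almost everywhere.

\smallskip
This proves Theorem~\ref{dec}, and with it Theorems~\ref{main} and~\ref{sharp}.\qed

\section{Conclusion}
\label{s5}

The exterior algebra entered only through (A) and (B). Let $T$ be any Fourier multiplier with symbol $P(\xi)/|\xi|^2$, where $P$ is a matrix of homogeneous quadratic polynomials with operator norm $\norm{P(\xi)}\le|\xi|^2$. In the proof of Proposition~\ref{level} we would write $(Tf,b)=(f,T^*b)$. Here $T^*b$ vanishes almost everywhere off $\Omega$ and $\norm{T^*b}_2\le\norm{b}_2$, which is all that the proof uses. This class of operators is closed under adjoints, so $\norm{T}_{p\to p}\le p^*-1$ for all $1<p<\infty$. The choice $P(\xi)=(\xi_1-i\xi_2)^2$ recovers the planar norm estimate of \cite{Ag}.

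\begin{thebibliography}{99}

\bibitem{Ag} A.~Agazzi, K.~Astala, R.~Ba\~nuelos, et al., \emph{Sharp higher integrability theory, Part~I: The $L^p$-norm of the Beurling--Ahlfors transform}, arXiv:2609.28311.

\bibitem{BM} A.~Baernstein II and S.~J.~Montgomery-Smith, \emph{Some conjectures about integral means of $\partial f$ and $\bar\partial f$}, Complex Analysis and Differential Equations (Uppsala, 1997), Uppsala Univ., 1999, 92--109.

\bibitem{BJ} R.~Ba\~nuelos and P.~Janakiraman, \emph{$L^p$-bounds for the Beurling--Ahlfors transform}, Trans. Amer. Math. Soc. \textbf{360} (2008), 3603--3612.

\bibitem{BL} R.~Ba\~nuelos and A.~Lindeman II, \emph{A martingale study of the Beurling--Ahlfors transform in $\R^n$}, J. Funct. Anal. \textbf{145} (1997), 224--265.

\bibitem{BS} H.~Brezis and G.~Stampacchia, \emph{Sur la r\'egularit\'e de la solution d'in\'equations elliptiques}, Bull. Soc. Math. France \textbf{96} (1968), 153--180.

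\bibitem{Bu} D.~L.~Burkholder, \emph{Sharp inequalities for martingales and stochastic integrals}, Ast\'erisque \textbf{157--158} (1988), 75--94.

\bibitem{CCLZ} F.~Chen, S.~Chewi, J.~Lu and M.~S.~Zhang, \emph{Sharp Gaussian divergence and Bernstein--Markov inequalities}, arXiv:2609.32851.

\bibitem{DP} K.~Domelevo and S.~Petermichl, \emph{The Bellman function of the Beurling--Ahlfors transform}, arXiv:2612.35448.

\bibitem{Hy} T.~Hyt\"onen, \emph{On the norm of the Beurling--Ahlfors operator in several dimensions}, Canad. Math. Bull. \textbf{54} (2011), 113--125; arXiv:0809.3127.

\bibitem{Iw} T.~Iwaniec, \emph{Extremal inequalities in Sobolev spaces and quasiconformal mappings}, Z. Anal. Anwendungen \textbf{1} (1982), no.~6, 1--16.

\bibitem{IM} T.~Iwaniec and G.~Martin, \emph{Geometric function theory and non-linear analysis}, Oxford University Press, 2001.

\bibitem{NV} F.~Nazarov and A.~Volberg, \emph{Heat extension of the Beurling operator and estimates for its norm}, St. Petersburg Math. J. \textbf{15} (2004), 563--573.

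\bibitem{OSS} Ouyang, Spector and Stockdale, preprint on the dimension-free weak type $(1,1)$ bound for the vector Riesz transform; cited here after \cite{CCLZ}, where it is reference~47.

\bibitem{PSW} S.~Petermichl, L.~Slavin and B.~D.~Wick, \emph{New estimates for the Beurling--Ahlfors operator on differential forms}, J. Operator Theory \textbf{65} (2011), 307--324; arXiv:0901.0345.

\bibitem{SH} \emph{Sharp higher integrability and extremal distributions for mappings of bounded distortion}, preprint, arXiv:2612.42134.

\end{thebibliography}

\end{document}
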